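\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{chapter}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\hr}{\widehat\rho}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}

\title{Soliton Resolution and Radiation Reaction for the Maxwell--Lorentz System with Arbitrary Charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a rigid, spherically symmetric charge moving in its own electromagnetic field in $\R^3$.

First, we show that every solution of finite energy has a mean velocity $v_+$. If $v_+\ne0$, the solution splits, in the energy norm, into a soliton and a free Maxwell wave. The same holds if $v_+=0$, unless the Fourier transform of the charge density vanishes at a positive proportion of the multiples of some frequency. An example shows that this exception cannot simply be dropped. The charge need not be small, the Wiener condition is not assumed, and the data need not be localized or close to a soliton. We also derive the Abraham--Lorentz--Dirac force in slowly varying external fields, for charges of any size.

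Second, we prove the linear estimate behind these results. Following Beceanu's approach to the Schr\"odinger equation with a moving potential, we invert the Duhamel kernel by Wiener's theorem and show that the inverse survives a drift of the velocity. The passage to large data rests on a new rigidity theorem for radiationless motions.
\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{Main result}
Consider the Maxwell--Lorentz system, also called the Abraham model:
\begin{equation}\label{ML}
\begin{aligned}
&\partial_tE=\nabla\times B-\rho(x-q)v, && \nabla\cdot E=\rho(x-q),\\
&\partial_tB=-\nabla\times E, && \nabla\cdot B=0,\\
&\dot p=\int(E+v\times B)\,\rho(x-q)\,dx, && v=\dot q,\quad p=\frac{mv}{\sqrt{1-|v|^2}}.
\end{aligned}
\end{equation}
The bare mass $m$ is positive. The charge density $\rho\in L^2(\R^3)$ is real, radial, compactly supported and not identically zero. A \emph{finite energy solution} is a distributional solution with $(E,B)\in C([0,\infty);L^2)$, $q\in C^2$ and $|\dot q|<1$.

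For $|v|<1$ the system has the \emph{solitons} $q(t)=q(0)+tv$, $(E,B)=W_v(x-q(t))$, where
\begin{equation}\label{sol}
W_v=(E_v,B_v)=\big(-\nabla\phi_v+v\,(v\cdot\nabla\phi_v),\,-v\times\nabla\phi_v\big),\quad
\widehat\phi_v(k)=\frac{\hr(k)}{|k|^2-(v\cdot k)^2}.
\end{equation}
Let $U(t)$ be the free Maxwell group on divergence-free pairs in $L^2$.

\begin{theorem}[Main result]\label{main}
For every finite energy solution of \eqref{ML} the limit $v_+=\lim_{t\to\infty}q(t)/t$ exists, and $|v_+|<1$. Suppose that $v_+\neq0$ or that $\rho$ satisfies Assumption~\ref{A}. Then:
\begin{enumerate}
\item $\dot q(t)\to v_+$ and $\ddot q(t)\to0$ as $t\to\infty$.
\item There is a divergence-free pair $Y_+\in L^2$ such that
\[
(E,B)(t)=W_{v_+}(\cdot-q(t))+U(t)Y_++r(t),\qquad \|r(t)\|_2\to0.
\]
\end{enumerate}
If in addition $v_+$ is regular, as is always the case when $v_+\ne0$, then:
\begin{enumerate}
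\setcounter{enumi}{2}
\item $\ddot q\in L^2(0,\infty)$.
\item Suppose that, for some $|w|<1$ and $\alpha>3/2$, the pair $Y_0=(E,B)(0)-W_w(\cdot-q(0))$ is $C^1$ outside a ball and satisfies $|Y_0|+|x||\nabla Y_0|\le C|x|^{-\alpha}$ there. Then
\[
|\ddot q(t)|\le C\langle t\rangle^{-\alpha},\qquad |\dot q(t)-v_+|+\|r(t)\|_2\le C\langle t\rangle^{1-\alpha}.
\]
In particular $q(t)-tv_+$ converges if $\alpha>2$. If $Y_0$ has compact support, the decay is exponential.
\end{enumerate}
\end{theorem}

Assumption~\ref{A} and regular velocities are defined in Section~\ref{spec}. The assumption holds for the uniformly charged ball and, in a sense made precise there, for generic densities. For smooth $\rho$, every datum of finite energy generates a unique global solution \cite{KS}. For rough $\rho$ the theorem applies to any solution, and uniqueness is not used.

The same method identifies the effective equation of motion in a slowly varying external field. Set
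\[
Q=\int\rho\,dx,\qquad \Gamma=(1-|v|^2)^{-1/2},\qquad P(v)=m\Gamma v+\int E_v\times B_v\,dx .
\]

\begin{theorem}[Radiation reaction]\label{rr}
Let $\rho$ be smooth, let $V$ be a compact set of regular velocities, and let $\mathcal F(x,v)$ be bounded in $C^2$. Add the force $F=\eps\mathcal F(\eps q,v)$ to the equation for $\dot p$. There are $\eps_0,c,C>0$, depending only on $\rho$, $m$, $V$ and $\|\mathcal F\|_{C^2}$, with the following property. If $0<\eps\le\eps_0$ and $(E,B)(0)=W_{v(0)}(\cdot-q(0))$, then, for as long as $v(t)$ stays in $V$, one has $|\dot v|\le C\eps$ and
\begin{multline}\label{LAD}
\frac d{dt}P(v)=F+\frac{Q^2}{6\pi}\Big[\frac d{dt}\big(\Gamma^2\dot v+\Gamma^4(v\cdot\dot v)v\big)-\big(\Gamma^4|\dot v|^2+\Gamma^6(v\cdot\dot v)^2\big)v\Big]+\mathcal E,\\
|\mathcal E(t)|\le C(\eps^3+\eps e^{-ct}).
\end{multline}
\end{theorem}

The term proportional to $Q^2$ is the Abraham--Lorentz--Dirac force. The letters $c$ and $C$ denote positive constants that may change from line to line. In the proof of Theorem~\ref{main} they may depend on the solution.

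\section{Background and history of the problem}
System \eqref{ML} is Abraham's model of the classical electron. It is a translation-invariant Hamiltonian field theory with a six-dimensional family of solitons. Soliton resolution, which here amounts to asymptotic completeness, is the statement that every finite energy solution becomes a soliton plus free radiation. The monographs of Spohn \cite{Sp} and Komech--Kopylova \cite{KK} describe what is known. The results fall into two groups.

The first group assumes the \emph{Wiener condition}
\begin{equation}\label{W}
\hr(k)\neq0\quad\text{for all }k\in\R^3 .
\end{equation}
Komech, Spohn and Kunze \cite{KSK} introduced it for a scalar field. They observed that the total radiated energy is finite, and concluded by Wiener's Tauberian theorem that the acceleration tends to zero. Komech--Spohn \cite{KS} carried this over to \eqref{ML}. Imaikin--Komech--Mauser \cite{IKM} then showed that the velocity converges and that the field approaches a soliton on bounded sets around the particle. These theorems need spatial decay of the data and give no rate. Convergence in the global norm, still under \eqref{W}, was proved by Imaykin--Komech--Spohn \cite{IKS2} for data close to a soliton in a weighted norm. Condition \eqref{W} fails for the uniform ball, and arbitrarily small changes of $\rho$ can destroy it.

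The second group assumes that the charge is small. The acceleration solves an integral equation with memory, which can then be inverted by a Neumann series. In this way Imaikin--Komech--Spohn \cite{IKS1} obtained scattering in the global norm for decaying data, with rates like those in Theorem~\ref{main}. Smallness is also assumed in the derivations of effective dynamics by Komech--Kunze--Spohn \cite{KKS} and of radiation reaction by Kunze--Spohn \cite{KuS}.

The closest results to Theorem~\ref{main} are thus \cite{IKM}, \cite{IKS1} and \cite{IKS2}, and the closest to Theorem~\ref{rr} is \cite{KuS}. To our knowledge, soliton resolution in the energy norm was not known for large data and large charge, even under \eqref{W}. Nor was it known, for any charge, without decay of the data.

Our replacement for the Neumann series comes from Beceanu \cite[Sections 3.2 and 3.7]{Be}. He considered a Schr\"odinger equation whose potential moves with a variable velocity. The change of velocity produces a first-order term, which is not a small perturbation of the generator. He placed this term in the free propagator and looked only at the Duhamel kernel between two localizing factors. At constant velocity, Wiener's theorem inverts this kernel in a Banach algebra, with no smallness condition. A slow drift changes the kernel only slightly, and invertibility is an open condition. We apply this idea with the charge density as the localizing factor.

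\section{Radiationless motions}
To use a linear estimate for large data, one must show that the particle eventually moves almost uniformly. The obstruction is accelerated motion that does not radiate. Let
\[
\sigma(s)=\int_{\R^2}\rho(s,y)\,dy,
\]
and let $\Pi_\om$ be the orthogonal projection onto $\om^\perp$.

\begin{definition}
A path $q\in C^1(\R;\R^3)$ with $\sup|\dot q|<1$ is \emph{radiationless} if
\begin{equation}\label{norad}
\int_\R\sigma'\big(s+\tau-\om\cdot q(\tau)\big)\,\Pi_\om\dot q(\tau)\,d\tau=0\qquad\text{for all }s\in\R,\ \om\in S^2 .
\end{equation}
It is \emph{uniform} if $\dot q$ is constant.
\end{definition}

Up to sign, the integral in \eqref{norad} is the wave emitted in the direction $\om$. Schott \cite{Sch} found that a charged shell can move periodically without radiating. Bohm--Weinstein \cite{BW} proposed self-sustained oscillations, and Goedecke \cite{Go} gave further examples. The periodic examples come from zeros of $\hr$ at all multiples of one frequency. We show that every nonuniform radiationless motion, periodic or not, requires a resonance of this kind.

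\begin{theorem}\label{rigid}
Let $q$ be radiationless and not uniform. Then $q$ is bounded, and there is $\Omega>0$ such that $\hr(k)$ vanishes on the spheres $|k|=n\Omega$ for a set of integers $n\ge1$ of positive upper density.
\end{theorem}

The proof differentiates \eqref{norad} in a complex null direction, a device familiar from inverse problems, and then uses Runge's theorem. The last step applies Cohen's idempotent theorem in the way that Meyer \cite{Me} and Kolountzakis--Lagarias \cite{KL} did for Poisson formulas and tilings of the line.

\section{Setting and notations}
We use $\widehat u(k)=\int e^{-ik\cdot x}u\,dx$ and regard $\hr$ as a function of one variable, $\hr(\kappa)=\widehat\sigma(\kappa)$. It is even, real on $\R$, and entire of exponential type. Put
\[
Z=\{0\}\cup\{\kappa\in\R\mid\hr(\kappa)=0\}.
\]
By Jensen's formula,
\begin{equation}\label{jensen}
\#\big(Z\cap[-\ell,\ell]\big)\le C(1+\ell).
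\end{equation}
Since $\rho\in L^2$, the even function $\sigma$ lies in $H^1(\R)$. Let $[-R,R]$ be the convex hull of its support, so that $\pm R$ belong to the support of $\sigma'$. The function $\gamma=\sigma*\sigma$ is even, of class $C^2$, and supported in $[-2R,2R]$.

We write $d\om$ for the surface measure on $S^2$ divided by $8\pi^2$, and $\iint$ for integration over $\R\times S^2$ with respect to $ds\,d\om$. Let $\mathcal H$ be the space of square integrable $f:\R\times S^2\to\R^3$ with $f(s,\om)\perp\om$. Its norm is $\|\cdot\|$.

For $|v|<1$ define $M(v)=\partial p/\partial v$, a symmetric matrix with $M(v)\ge m$, and
\[
\beta=1-\om\cdot v,\qquad g(v,\om)=\beta^{-1}\Pi_\om v,\qquad L(v,\om)=(\beta I+\om v^T)\Pi_\om .
\]
If $Dg$ is the derivative of $g$ in $v$, then
\begin{equation}\label{alg}
Dg=\beta^{-2}L^T,\qquad (I+\om g^T)\Pi_\om=\beta^{-1}L .
\end{equation}

For a path with $|\dot q|\le\bar v<1$, let
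\[
\vt_\om(t)=t-\om\cdot q(t),\qquad G_\om\big(\vt_\om(t)\big)=g(\dot q(t),\om),\qquad T_0=\frac{2R}{1-\bar v}.
\]
This defines $G_\om$, because $\dot\vt_\om=\beta\ge1-\bar v$. In this notation, \eqref{norad} says that $\sigma'*G_\om=0$.

\section{The spectral assumption and regular velocities}\label{spec}
\begin{assumption}\label{A}
For every $\Omega>0$, the set of integers $n\ge1$ with $\hr(n\Omega)=0$ has density zero.
\end{assumption}

This is much weaker than \eqref{W}. If it fails, then some positive number is a difference of two positive zeros of $\hr$ infinitely often. For the uniform ball of radius $1$, the positive zeros solve $\tan\kappa=\kappa$. They are $(j+\frac12)\pi-\delta_j$, with $\delta_j$ strictly decreasing to $0$. No difference repeats infinitely often, so Assumption~\ref{A} holds.

The assumption is also generic. Let $\rho_1$ satisfy \eqref{W}, let $\rho$ not be a multiple of $\rho_1$, and set $\varphi=\hr/\hr_1$. For $n\neq n'$ the analytic equation $\varphi(n\Omega)=\varphi(n'\Omega)$ has at most countably many solutions $\Omega$. Hence $\rho+b\rho_1$ satisfies Assumption~\ref{A} for all but countably many $b\in\R$.

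Some assumption is necessary when $v_+=0$. In Appendix~\ref{circle} we construct a smooth $\rho\geq0$, a mass $m>0$ and a finite energy solution whose particle moves on a circle forever.

For $\lambda\in Z\setminus\{0\}$ put
\begin{equation}\label{mu}
\mu(\lambda)=\frac1{3\pi^2}\int_0^\infty\frac{\kappa^2\hr(\kappa)^2}{\kappa^2-\lambda^2}\,d\kappa .
\end{equation}

\begin{definition}
The mass $m$ is \emph{exceptional} if $m+\mu(\lambda)=0$ for some $\lambda\in Z\setminus\{0\}$. A velocity $w$, $|w|<1$, is \emph{regular} unless $w=0$ and $m$ is exceptional.
\end{definition}

There are at most countably many exceptional masses, and none under \eqref{W}. If $m$ is exceptional and $v_+=0$, we claim no rate of convergence.

\section{Linear results}
The \emph{memory kernel} of a path $q$ with velocity $v$ is the matrix
\begin{equation}\label{K}
K(t,\tau)=\int\gamma'\big(\vt_\om(t)-\vt_\om(\tau)\big)\,L(v(t),\om)\,Dg(v(\tau),\om)\,d\om,\qquad \tau\le t .
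\end{equation}
It is bounded and vanishes for $t-\tau\ge T_0$. For a uniform path of velocity $w$ it equals $K_w(t-\tau)$, where
\begin{equation}\label{Kw}
K_w(t)=\int\gamma'(\beta t)\,\beta^{-2}LL^T\,d\om,\qquad t\ge0,
\end{equation}
with $\beta$ and $L$ evaluated at $w$. Since $\gamma'$ is Lipschitz, for $|w|\le\bar v$ we have
\begin{equation}\label{comp}
|K(t,\tau)-K_w(t-\tau)|\le C\,\mathbf 1_{\{t-\tau\le T_0\}}\sup_{[\tau,t]}|v-w| .
\end{equation}

\begin{theorem}[see Section \ref{timedep}]\label{lin}
Let $V$ be a compact set of regular velocities. There are $\delta,c,C>0$ with the following property. Let $q\in C^2([t_0,t_1])$ satisfy $v=\dot q\in V$ and $|\ddot q|\le\delta$. If $b$ and $h$ are continuous and
\[
M(v(t))\,b(t)-\int_{t_0}^tK(t,\tau)\,b(\tau)\,d\tau=h(t)\qquad\text{on }[t_0,t_1],
\]
then
\[
|b(t)|\le C|h(t)|+C\int_{t_0}^te^{-c(t-\tau)}|h(\tau)|\,d\tau .
\]
\end{theorem}

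The kernel need not be small, the velocity may travel over all of $V$, and the constants do not depend on $t_1-t_0$.

\chapter{The Nonlinear Result}

\section{Deriving the memory equation}
Fix a finite energy solution and write $a=\dot v$. Let $f(t)\in\mathcal H$ be the translation representation of $(E,B)(t)$. By Lemma~\ref{LP},
\begin{equation}\label{tr}
(\partial_t+\partial_s)f=-\sigma'(s-\om\cdot q)\,\Pi_\om v,\qquad
\dot p=\iint\sigma'(s-\om\cdot q)\,L(v,\om)f .
\end{equation}
The soliton $W_v(\cdot-q)$ is represented by $S_{v,q}=-\sigma(s-\om\cdot q)\,g(v,\om)$.

\begin{lemma}\label{cons}
The quantities $\sqrt{m^2+|p|^2}+\frac12\|f\|^2$ and
\[
P_{\rm tot}=p-\iint\sigma(s-\om\cdot q)f+\frac12\iint\om|f|^2
\]
are conserved. Consequently $|v|\le\bar v<1$, $\|f\|\le C$ and $|a|\le C$. Moreover,
\begin{equation}\label{DP}
DP(v)=M(v)+\gamma(0)\int\beta^{-3}LL^T\,d\om,\qquad |P(v)-P(w)|\ge m|v-w| .
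\end{equation}
\end{lemma}

\begin{proof}
After the shift $s\mapsto s+t$, both $f$ and $\sigma(s-\om\cdot q)$ are $C^1$ functions of $t$ with values in $L^2$. With $\sigma$ and $\sigma'$ evaluated at $s-\om\cdot q$, we get
\[
\frac d{dt}\frac{\|f\|^2}2=-\iint\sigma'\,v\cdot f,\quad
\frac d{dt}\iint\frac{\om|f|^2}2=-\iint\sigma'(v\cdot f)\,\om,\quad
\frac d{dt}\iint\sigma f=\iint\sigma'\beta f .
\]
Since $Lf=\beta f+(v\cdot f)\om$ and $v\cdot Lf=v\cdot f$, both conservation laws follow from \eqref{tr}. The bounds follow from conservation of energy and \eqref{tr}.

By Lemma~\ref{LP}, $P(v)$ is the value of $P_{\rm tot}$ at $f=S_{v,q}$. Thus
\[
P(v)=p+\gamma(0)\int\big(g+\tfrac12|g|^2\om\big)\,d\om .
\]
Differentiating and using \eqref{alg} gives the formula for $DP$. It shows that $DP\ge m$, which implies the last inequality.
\end{proof}

Subtract the moving soliton by setting $z(t)=f(t)-S_{v(t),q(t)}$, and let $z_0=z(0)$. Then $(\partial_t+\partial_s)z=\sigma(s-\om\cdot q)\,Dg\,a$, so
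\begin{equation}\label{z}
z(t,s+t,\om)=z_0(s,\om)+\int_0^t\sigma\big(s+\vt_\om(\tau)\big)\,Dg(v(\tau),\om)\,a(\tau)\,d\tau .
\end{equation}

\begin{lemma}\label{mem}
The acceleration satisfies
\begin{equation}\label{volt}
M(v(t))\,a(t)-\int_0^tK(t,\tau)\,a(\tau)\,d\tau=h(t),
\end{equation}
where $h(t)=\iint\sigma'(s+\vt_\om(t))\,L(v(t),\om)\,z_0$. One has $h(t)\to0$ and $h\in L^2(0,\infty)$. For $t\ge T_0$,
\begin{equation}\label{osc}
|a(t)|\le C|h(t)|+C\sup_{t-T_0\le\tau\le t}|v(\tau)-v(t)| .
\end{equation}
\end{lemma}

\begin{proof}
The soliton exerts no force, because $\int\sigma\sigma'\,ds=0$. Insert \eqref{z} in \eqref{tr} and use $\int\sigma(s-d)\sigma'(s)\,ds=\gamma'(d)$. This gives \eqref{volt}.

Next, $|h(t)|$ is at most $C$ times the $L^2$ norm of $z_0$ on the slab $|s+\vt_\om(t)|\le R$. Each point $(s,\om)$ lies in this slab during a time interval of length at most $T_0$. Hence $h\to0$ and $h\in L^2$.

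Finally, let $w=v(t)$. Replacing $K$ by $K_w$ in \eqref{volt} produces an admissible error, by \eqref{comp} and $|a|\le C$. An integration by parts gives
\[
\int_{t-T_0}^tK_w(t-\tau)a(\tau)\,d\tau=\int_{t-T_0}^tK_w'(t-\tau)\big(v(\tau)-w\big)\,d\tau ,
\]
and \eqref{osc} follows.
\end{proof}

\section{The radiation field}
Define
\begin{equation}\label{zplus}
z_+(s,\om)=z_0(s,\om)+\int_0^\infty\sigma\big(s+\vt_\om(\tau)\big)\,Dg\,a\,d\tau,\qquad A(t)=\int_{t-T_0}^t|a(\tau)|\,d\tau .
\end{equation}
For each $(s,\om)$, the first integral extends over a bounded interval.

\begin{lemma}\label{rad}
The function $z_+$ belongs to $\mathcal H$. With $P_+=P_{\rm tot}-\frac12\iint\om|z_+|^2$, we have as $t\to\infty$
\begin{equation}\label{key}
\|z(t)-z_+(\cdot-t)\|+|P(v(t))-P_+|\le CA(t)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Where $s+\vt_\om(t)>R$, the times $\tau>t$ do not contribute to \eqref{zplus}, so $z(t,s+t,\om)=z_+(s,\om)$. These regions increase to $\R\times S^2$ and $\|z(t)\|$ is bounded. Hence $z_+\in\mathcal H$.

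Where $s+\vt_\om(t)\le R$, the integral in \eqref{z} is $O(A(t))$, and it vanishes unless $s+\vt_\om(t)\ge-R$. The norms of $z_0$ and $z_+$ on this region tend to zero. So the norm of $z(t,\cdot+t)$ on it is at most $CA(t)+o(1)$, and the first term of \eqref{key} is bounded as claimed.

Substituting $f=S_{v,q}+z$ in $P_{\rm tot}$ gives
\[
P_{\rm tot}=P(v)+\frac12\iint\om|z|^2+O\big(\|z\|_{L^2(|s-\om\cdot q|\le R)}\big).
\]
The bound for the second term follows.
\end{proof}

Since $|a|\le C$, every sequence $t_n\to\infty$ has a subsequence along which $q(t_n+\cdot)-q(t_n)$ converges in $C^1_{\rm loc}(\R)$. We call the limits \emph{limit trajectories}.

\begin{lemma}\label{limit}
Every limit trajectory is radiationless.
\end{lemma}

\begin{proof}
We have $Dg\,a\,d\tau=G_\om'(\theta)\,d\theta$ with $\theta=\vt_\om(\tau)$. For fixed $s$ and large $n$, integration by parts therefore gives
\[
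(z_+-z_0)\big(s-\vt_\om(t_n),\om\big)=-\int\sigma'(s+\theta)\,G_\om\big(\theta+\vt_\om(t_n)\big)\,d\theta .
\]
The left side tends to zero in $L^2_{\rm loc}(\R\times S^2)$, because $z_+-z_0\in\mathcal H$. The functions $G_\om(\theta+\vt_\om(t_n))$ converge locally uniformly in $(\theta,\om)$ to the function $G_\om$ of the limit trajectory. So the integral in \eqref{norad}, which is continuous in $(s,\om)$, vanishes for that trajectory.
\end{proof}

\section{The rigidity argument: powers of the trajectory}
In this section $q$ is any radiationless path. Fix an orthonormal basis $e_1,e_2,\om$ of $\R^3$ and let $\nu=e_1+ie_2$. Dot products of complex vectors are bilinear, so $\nu\cdot\nu=\nu\cdot\om=0$. Define $\zeta:\R\to\C$ by
\[
\zeta\big(\vt_\om(t)\big)=\nu\cdot q(t).
\]
This function is $C^1$, with bounded derivative $\zeta'=\nu\cdot G_\om$.

\begin{lemma}\label{powers}
For every $n\ge1$, $\sigma*\zeta^n$ is a polynomial.
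\end{lemma}

\begin{proof}
Let $\psi=\sigma'*\varphi$ with $\varphi\in C_c^\infty(\R)$, and fix $s$. By \eqref{norad}, for all $O\in SO(3)$,
\[
\Phi(O):=\int\psi\big(s+\tau-O\om\cdot q(\tau)\big)\,O\nu\cdot\dot q(\tau)\,d\tau=0 .
\]
The integrand is smooth in $O$ and is supported in a fixed compact interval in $\tau$.

For a real antisymmetric matrix $X$, let $\partial_X$ be the vector field $\partial_X\Phi(O)=\frac d{dr}\Phi(Oe^{rX})|_{r=0}$. Extend this definition complex linearly in $X$, and choose $X=\nu\om^T-\om\nu^T$. Then $X\om=\nu$ and $X\nu=0$, so that
\[
\partial_X(O\om)=O\nu,\qquad\partial_X(O\nu)=0 .
\]
The identity $\partial_X^{\,n-1}\Phi(I)=0$ thus reads
\[
\int\psi^{(n-1)}\big(s+\vt_\om(\tau)\big)\,(\nu\cdot q)^{n-1}\,\nu\cdot\dot q\,d\tau=0 .
\]
Equivalently, $\int\psi^{(n)}(s+\theta)\,\zeta(\theta)^n\,d\theta=0$. Since $s$ and $\varphi$ are arbitrary and $\sigma$ is even, the derivative of order $n+1$ of $\sigma*\zeta^n$ vanishes.
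\end{proof}

\begin{lemma}\label{dich}
Either $\zeta$ is affine, or $\zeta$ is bounded and $\sigma'*\zeta^n=0$ for all $n\ge0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{powers}, the tempered distribution $\widehat{\zeta^n}$ is supported in $Z$. At a point $\lambda\in Z\setminus\{0\}$, its order is less than the multiplicity $n_\lambda$ of $\lambda$ as a zero of $\hr$. For $\lambda\in Z$ choose $\chi_\lambda$ such that $\widehat\chi_\lambda\in C_c^\infty$ equals $1$ near $\lambda$ and $0$ near the other points of $Z$.

The function $\chi_0*\zeta$ is a Lipschitz polynomial, hence affine. The difference $\zeta-\chi_0*\zeta$ is bounded, because $\zeta$ is Lipschitz and $\int\chi_0=1$. Thus $\zeta(s)=ks+b(s)$, with $k\in\C$ and $b$ bounded.

Let $\lambda\in Z\setminus\{0\}$. The bounded function $\chi_\lambda*b$ has spectrum in $\{\lambda\}$, so it equals $b_\lambda e^{i\lambda s}$. Convolution with $\chi_\lambda$ annihilates polynomials. For $n\ge2$, the binomial formula therefore gives
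\[
(\chi_\lambda*\zeta^n)(s)=nk^{n-1}b_\lambda\,s^{n-1}e^{i\lambda s}+O(\langle s\rangle^{n-2}).
\]
The left side is $O(\langle s\rangle^{n_\lambda-1})$. Taking $n=n_\lambda+1$, we find $kb_\lambda=0$.

If $k\neq0$, then $\widehat b$ is supported at $0$, so $b$ is constant and $\zeta$ is affine. If $k=0$, then $\zeta$ is bounded, and each polynomial $\sigma*\zeta^n$ is constant.
\end{proof}

\section{The rigidity argument: zeros of the Fourier transform}
We use Cohen's idempotent theorem \cite{Co} in the following form. If the indicator function of a set $\Lambda\subset\R$ is the Fourier transform of a finite measure on the Bohr compactification of $\R$, then $\Lambda$ is a finite Boolean combination of cosets of subgroups of $\R$.

\begin{proposition}\label{zeros}
Let $\zeta:\R\to\C$ be a nonconstant $C^1$ function, with $\zeta$ and $\zeta'$ bounded. If $\sigma'*\zeta^n=0$ for all $n\ge0$, then Assumption~\ref{A} fails.
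\end{proposition}

\begin{proof}
The hypothesis is invariant under invertible affine maps of $\C$. It implies that, for $I=[\theta-R,\theta+R]$,
\begin{equation}\label{runge}
\int_I\sigma'(\theta-s)\,\Phi(\zeta(s))\,ds=0
\end{equation}
whenever $\Phi$ is a uniform limit of polynomials on $\zeta(I)$.

\emph{Step 1: choice of a line.} We may assume that $\Imm\zeta$ is not constant. For $\eps>0$ and $y\in\R$ let
\[
N_\eps(y)=\liminf_{\ell\to\infty,\ \ell\in\Z}\ \frac1{2\ell}\int_{-\ell}^\ell\frac{\eps\,ds}{\eps^2+(\Imm\zeta(s)-y)^2}.
\]
Fatou's lemma gives $\int N_\eps\,dy\le\pi$. A second application gives $\liminf_jN_{1/j}(y)<\infty$ for almost every $y$. By Sard's theorem, we may choose such a $y$ that lies in the range of $\Imm\zeta$ and is a regular value. Subtracting $iy$, we take $y=0$. Then $N_\eps(0)\le C$ along a sequence $\eps\to0$, and the set $\Sigma=\{s\mid\zeta(s)\in\R\}$ is nonempty and locally finite.

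\emph{Step 2: the rightmost crossing recurs.} We claim that for each $s_0\in\Sigma$ there is $s_1\in\Sigma\cap[s_0-2R,s_0)$ with $\zeta(s_1)\ge\zeta(s_0)$.

Suppose not, and let $I=[s_0-2R,s_0]$ and $x_0=\zeta(s_0)$. Then $s_0$ is the only point of $I$ that $\zeta$ maps into $[x_0,\infty)$. Also $\zeta'(s_0)\ne0$. Hence, for a small disc $\Delta$ centred at $x_0$, the set $I\cap\zeta^{-1}(\Delta)$ is an interval $(s_0-\eta,s_0]$ on which $|\zeta-x_0|$ is strictly decreasing. Each circle in $\Delta$ about $x_0$ meets $\zeta(I)$ in exactly one point. The rest of that circle is connected and meets the ray $(x_0,\infty)$. Thus $\Delta\setminus\zeta(I)$ lies in the unbounded component of $\C\setminus\zeta(I)$.

By Runge's theorem, \eqref{runge} applies to $\Phi(x)=(x-x')^{-1}$ for every $x'\in\Delta\setminus\zeta(I)$. So the image under $\zeta$ of the measure $\sigma'(s_0-R-s)\,ds$ has a Cauchy transform that vanishes almost everywhere in $\Delta$. Applying $\bar\partial$, we see that this measure vanishes in $\Delta$. As $\zeta$ is injective on $(s_0-\eta,s_0]$, we get $\sigma'=0$ near $-R$. This contradicts the choice of $R$ and proves the claim.

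The same argument applies to $(s_0,s_0+2R]$. Starting from any point of $\Sigma$, we can therefore reach the finite set $\Sigma\cap[0,2R]$ in finitely many steps without decreasing $\zeta$. So $\zeta$ attains its maximum on $\Sigma$, and by the claim it does so infinitely often. Subtracting the maximum, we arrange that
\[
\zeta(\R)\cap(0,\infty)=\emptyset,\qquad \Lambda:=\zeta^{-1}(0)\ \text{ is infinite and locally finite.}
\]

\emph{Step 3: peak functions.} For $0<\eps\le1$, using the principal square root, let
\[
\Psi(\xi)=\frac{1+3\xi}{(1+\xi)^3},\qquad u_\eps=\Psi\big(\sqrt{-\zeta/\eps}\,\big).
\]
The function $\Psi$ is bounded on $\Ree\xi\ge0$. For $\eta>0$, the function $x\mapsto\Psi(\sqrt{(\eta-x)/\eps})$ is holomorphic on the simply connected set $\C\setminus[\eta,\infty)$, so \eqref{runge} applies to it. Letting $\eta\to0$, we obtain $\sigma'*u_\eps=0$.

The function $u_\eps$ is continuous and equals $1$ on $\Lambda$. Off $\Lambda$ we have $u_\eps'=3\eps^{-1}\zeta'(1+\xi)^{-4}$, where $\xi=\sqrt{-\zeta/\eps}$. Since $|1+\xi|^2\ge1+|\zeta|/\eps$,
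\begin{equation}\label{peak}
|u_\eps|+\eps|u_\eps'|\le\frac{C\eps}{\eps+|\zeta|}.
\end{equation}
In particular, $u_\eps\to\mathbf 1_\Lambda$ pointwise as $\eps\to0$.

Now $u_\eps$ is bounded and Lipschitz, and its spectrum lies in the locally finite set $Z$. Convolution with an approximate identity whose Fourier transform has compact support turns it into a trigonometric polynomial. So $u_\eps$ is almost periodic, with frequencies in $Z$. Denote its coefficients by $c_\lambda$; those of $u_\eps'$ are $i\lambda c_\lambda$. Along the sequence from Step 1, Bessel's inequality and \eqref{peak} give
\[
\sum_{\lambda\in Z}(1+\eps^2\lambda^2)|c_\lambda|^2\le C\eps N_\eps(0)\le C\eps .
\]
By the Cauchy--Schwarz inequality, for every $Y\subset Z$,
\begin{equation}\label{l1}
\sum_{\lambda\in Y}|c_\lambda|\le C\Big(\sum_{\lambda\in Y}\frac{\eps}{1+\eps^2\lambda^2}\Big)^{1/2}.
\end{equation}

\emph{Step 4: an arithmetic progression.} For $Y=Z$, the right side of \eqref{l1} is bounded, by \eqref{jensen}. Hence $u_\eps=\sum c_\lambda e^{i\lambda s}$ converges absolutely. The measures $\sum c_\lambda\delta_\lambda$ on the Bohr compactification are bounded, and any weak-$*$ cluster point has Fourier transform $\mathbf 1_\Lambda$. By Cohen's theorem, $\Lambda$ is a Boolean combination of cosets $C_1,\dots,C_N$.

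Since $\Lambda$ is infinite, it contains points $x<x'$ that belong to exactly the same cosets $C_i$. Let $J_i=\{j\in\Z\mid x+j(x'-x)\in C_i\}$. If $x\in C_i$, then $J_i=\Z$. Otherwise $J_i$ has at most one element, or is a nonzero residue class modulo some $n_i$. So $x+j(x'-x)\in\Lambda$ for all large multiples $j$ of the product of the $n_i$. In other words, $\Lambda$ contains a progression $\{s_0+jT\mid j\ge0\}$ with $T>0$.

Average the identity $u_\eps(s_0+jT)=1$ over $j$. With $\Omega=2\pi/T$, this gives
\[
1=\sum_{\lambda\in Z\cap\Omega\Z}c_\lambda e^{i\lambda s_0}.
\]
If $\{n\mid n\Omega\in Z\}$ had density zero, the right side of \eqref{l1} with $Y=Z\cap\Omega\Z$ would tend to zero with $\eps$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $v_1\neq v_2$ be two values of $\dot q$. If $\om$ is orthogonal to both, then $g(v_j,\om)=v_j$. Hence $g(v_1,\om)\ne g(v_2,\om)$ on a nonempty open set of directions $\om$. For each of them $\zeta$ is not affine, so Lemma~\ref{dich} shows that $\Pi_\om q$ is bounded and that $\sigma'*\zeta^n=0$ for all $n$. Using two independent directions, we see that $q$ is bounded. Proposition~\ref{zeros} gives the remaining assertion.
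\end{proof}

\section{The stability argument}
We return to the fixed finite energy solution. The next result shows that a single uniform limit trajectory determines the whole future, even when the radiation is large.

\begin{proposition}\label{capture}
Suppose that some limit trajectory is uniform, with a regular velocity $w$. Then $v(t)\to w$ and
\begin{equation}\label{abound}
|a(t)|\le Ce^{-ct}+C|h(t)|+C\int_0^te^{-c(t-\tau)}|h(\tau)|\,d\tau .
\end{equation}
\end{proposition}

\begin{proof}
Let $v(t_n+\cdot)\to w$ locally uniformly. By \eqref{osc}, $a(t_n+\cdot)\to0$ locally uniformly. Evaluating \eqref{key} at $t_n$ shows that $P_+=P(w)$. Therefore \eqref{key} and \eqref{DP} give
\begin{equation}\label{vw}
|v(t)-w|\le CA(t)+o(1).
\end{equation}
Let $V$ be a closed ball of regular velocities centred at $w$, and let $\delta$ be as in Theorem~\ref{lin}. By \eqref{vw}, there is $\delta_1\in(0,\delta]$ such that, for large $t$, the bound $|a|\le\delta_1$ on $[t-T_0,t]$ implies $v(t)\in V$.

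For large $n$ we have $|a|\le\delta_1/2$ on $[t_n-T_0,t_n]$. Consider any interval $[t_n,t^*]$ on which $|a|\le\delta_1$. There $v\in V$, and \eqref{volt} reads
\[
M(v)a-\int_{t_n}^tK(t,\tau)a(\tau)\,d\tau=h_n(t):=h(t)+\int_{t_n-T_0}^{t_n}K(t,\tau)a(\tau)\,d\tau .
\]
Since $\sup_{t\ge t_n}|h_n(t)|\to0$, Theorem~\ref{lin} improves the bound to $|a|\le\delta_1/2$ on $[t_n,t^*]$, once $n$ is large. By continuity, the bound then holds on $[t_n,\infty)$.

Fix such an $n$. We have $h_n=h$ for $t\ge t_n+T_0$, so Theorem~\ref{lin} yields \eqref{abound}. Hence $a\to0$, and \eqref{vw} gives $v\to w$.
\end{proof}

\section{Scattering}
\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that some limit trajectory is uniform with velocity $w\ne0$. By Proposition~\ref{capture}, $v_+=w$ and assertion 1 holds.

Otherwise every limit trajectory is bounded, by Lemma~\ref{limit} and Theorem~\ref{rigid}. We show that $q(t)/t\to0$. Given $\eps>0$, there is $\ell_0$ such that every large $t$ admits $\ell\in[1,\ell_0]$ with
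\[
|q(t+\ell)-q(t)|\le\eps\ell .
\]
Indeed, if not, some limit trajectory $q_*$ would satisfy $|q_*(\ell)|\ge\eps\ell$ for all $\ell\ge1$. Joining such intervals end to end gives $\limsup|q(t)|/t\le\eps$. Thus $v_+=0$.

If Assumption~\ref{A} holds in this second case, then every limit trajectory is both uniform and bounded, hence constant. So $v\to0$, and $a\to0$ by \eqref{osc}. This proves the existence of $v_+$ and assertion 1.

The function $z(t)$ represents the divergence-free pair $(E,B)(t)-W_{v(t)}(\cdot-q(t))$. Let $Y_+$ be the divergence-free pair represented by $z_+$. By Lemma~\ref{LP},
\begin{equation}\label{rem}
\|r(t)\|_2\le\|z(t)-z_+(\cdot-t)\|+C|v(t)-v_+| .
\end{equation}
Assertion 2 follows from \eqref{key} and assertion 1.

If $v_+$ is regular, then Proposition~\ref{capture} applies. Assertion 3 follows from \eqref{abound}, since $h\in L^2$.

For assertion 4, note that the representation of $Y_0$ differs from $z_0$ by a function with compact support in $s$. So for large $t$, $h(t)$ is the Lorentz force exerted on the particle by the free wave $U(t)Y_0$. The charge lies in the ball $|x|\le\bar vt+C$. There, Kirchhoff's formula expresses $U(t)Y_0$ through the values of $Y_0$ and $\nabla Y_0$ at distances comparable to $t$ from the origin. Hence $|h(t)|\le C\langle t\rangle^{-\alpha}$, and $h(t)=0$ for large $t$ if $Y_0$ has compact support. Now \eqref{abound} gives the bounds for $a$. By \eqref{z}, \eqref{zplus} and Minkowski's inequality, the right side of \eqref{rem} is at most $C\int_t^\infty|a|$. This gives the remaining bounds.
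\end{proof}

\section{Radiation reaction}
\begin{proof}[Proof of Theorem \ref{rr}]
Now $z_0=0$, and the computation in Lemma~\ref{mem} gives
\begin{equation}\label{voltF}
M(v)a-\int_0^tK(t,\tau)a(\tau)\,d\tau=F(t).
\end{equation}
In particular $|a(0)|\le C\eps$. As long as $|a|\le\delta$, Theorem~\ref{lin} gives $|a|\le C\eps$. For small $\eps$ this bound therefore holds throughout, by continuity.

Since $\gamma$ is smooth, \eqref{voltF} shows successively that $a\in C^1$ and $a\in C^2$. Let $\mathcal D=\partial_t+\partial_\tau$. For $b\in C^1$,
\[
\frac d{dt}\int_0^tKb\,d\tau=K(t,0)b(0)+\int_0^t\big(K\dot b+(\mathcal DK)b\big)\,d\tau .
\]
The operator $\mathcal D$ sends $\vt_\om(t)-\vt_\om(\tau)$ to $-\om\cdot(v(t)-v(\tau))$. Hence
\[
|\mathcal DK|\le C\eps,\qquad|\mathcal D^2K|\le C\big(\eps^2+\sup_{[\tau,t]}|\dot a|\big).
\]
Also $|\dot F|\le C\eps^2$ and $|\ddot F|\le C(\eps^3+\eps|\dot a|)$. The boundary terms at $\tau=0$ vanish for $t\ge T_0$.

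Differentiating \eqref{voltF}, we see that $\dot a$ solves the same equation with a right side of size $O(\eps^2+\eps\mathbf 1_{\{t\le T_0\}})$. Theorem~\ref{lin} gives $|\dot a|\le C(\eps^2+\eps e^{-ct})$. Differentiating again, $\ddot a$ solves it with a right side of size $O(\eps^3+\eps e^{-ct})$. After decreasing $c$, we obtain $|\ddot a|\le C(\eps^3+\eps e^{-ct})$. It follows that
\[
|G_\om'''(\vt_\om(t))|\le C(\eps^3+\eps e^{-ct}).
\]

For $t\le T_0$ every term of \eqref{LAD} is $O(\eps)$, so let $t\ge T_0$. We have $\int_0^\infty\gamma'(s)\,ds=-\gamma(0)$ and $-\int_0^\infty s\gamma'(s)\,ds=Q^2/2$. Taylor's formula gives
\begin{align*}
\int_0^tKa\,d\tau&=\int L\int_0^{2R}\gamma'(s)\,G_\om'\big(\vt_\om(t)-s\big)\,ds\,d\om\\
&=-\gamma(0)\int LG_\om'\,d\om+\frac{Q^2}2\int LG_\om''\,d\om+O(\eps^3+\eps e^{-ct}),
\end{align*}
where $G_\om'$ and $G_\om''$ are evaluated at $\vt_\om(t)$ in the last line. By \eqref{alg}, $G_\om'=\beta^{-3}L^Ta$. So, by \eqref{DP}, the first term combines with $M(v)a$ in \eqref{voltF} to give $\frac d{dt}P(v)$. Using \eqref{alg} again,
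\[
LG_\om''=(I+\om g^T)\frac{d}{dt}G_\om'=\frac d{dt}\big(\beta^{-4}LL^Ta\big)-\beta^{-5}|L^Ta|^2\om .
\]

It remains to integrate in $\om$. For $\xi\in\R^3$,
\[
|L^T\xi|^2=\beta^2|\xi|^2+2\beta(\om\cdot\xi)(v\cdot\xi)-\Gamma^{-2}(\om\cdot\xi)^2 .
\]
The required moments are the derivatives in $v$, up to order three, of $\int\beta^{-2}d\om=\Gamma^2/(2\pi)$. They give
\begin{align*}
\int\beta^{-4}LL^T\,d\om&=\frac1{3\pi}\big(\Gamma^2I+\Gamma^4vv^T\big),\\
\int\beta^{-5}|L^Ta|^2\om\,d\om&=\frac1{3\pi}\big(\Gamma^4|a|^2+\Gamma^6(v\cdot a)^2\big)v .
\end{align*}
This proves \eqref{LAD}.
\end{proof}

\chapter{Linear estimates}

\section{Wiener's theorem}
Let $\mathcal W$ be the Banach algebra, under convolution, of the matrix-valued measures $M\delta_0+k$, where $M\in\C^{3\times3}$ and $k\in L^1([0,\infty);\C^{3\times3})$. For $\Imm\lambda\le0$ write $\widehat k(\lambda)=\int_0^\infty e^{-i\lambda t}k(t)\,dt$.

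\begin{theorem}\label{wiener}
Suppose that $M$ is invertible and that $M+\widehat k(\lambda)$ is invertible for all $\Imm\lambda\le0$. Then $M\delta_0+k$ is invertible in $\mathcal W$.
\end{theorem}

The operator-valued version of this statement is the basis of \cite[Chapter 3]{Be}. Because the field acts on the particle through three components only, the classical matrix case, due to Paley and Wiener, suffices here. See \cite[Chapter 2, Theorem 4.1]{GLS}.

\section{The exceptional set}
\begin{lemma}\label{symbol}
If $w$ is regular, then $D_w(\lambda)=M(w)-\widehat K_w(\lambda)$ is invertible for all $\Imm\lambda\le0$. For $\lambda\in Z\setminus\{0\}$ one has $\widehat K_0(\lambda)=-\mu(\lambda)I$.
\end{lemma}

\begin{proof}
Let $\xi\in\C^3\setminus\{0\}$. The vector $L^T\xi=\Pi_\om(\beta\xi+(\om\cdot\xi)w)$ is a polynomial in $\om$. It equals $\beta\xi\neq0$ when $\om$ is orthogonal to $\Ree\xi$ and $\Imm\xi$. So it is nonzero for almost every $\om$.

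Since $\gamma'(t)=-\frac1{2\pi}\int_\R\kappa\,\hr(\kappa)^2\sin(\kappa t)\,d\kappa$, for $\Imm\lambda<0$ we have
\begin{equation}\label{stieltjes}
\langle D_w(\lambda)\xi,\xi\rangle=\langle M(w)\xi,\xi\rangle+\frac1{2\pi}\int\!\!\int_\R\frac{\kappa^2\hr(\kappa)^2}{\beta^2\kappa^2-\lambda^2}\,\frac{|L^T\xi|^2}{\beta}\,d\kappa\,d\om .
\end{equation}
This is positive if $\lambda^2<0$, and it has nonzero imaginary part otherwise. At $\lambda=0$, \eqref{Kw} and \eqref{DP} give $D_w(0)=DP(w)\ge m$.

Let $\lambda$ be real and nonzero. From \eqref{Kw} and $\int_0^\infty\gamma'(t)\sin(\kappa t)\,dt=-\frac\kappa2\hr(\kappa)^2$, we get
\[
\Imm\langle D_w(\lambda)\xi,\xi\rangle=-\frac\lambda2\int\hr(\lambda/\beta)^2\,\beta^{-4}|L^T\xi|^2\,d\om .
\]
If $w\ne0$, then $\lambda/\beta\notin Z$ for almost every $\om$, so this is nonzero. It is also nonzero if $w=0$ and $\lambda\notin Z$.

There remains the case $w=0$, $\lambda\in Z\setminus\{0\}$. Here $\beta=1$, $L=\Pi_\om$ and $\int\Pi_\om\,d\om=I/(3\pi)$. Since $\hr(\pm\lambda)=0$, we may pass to the real axis in \eqref{stieltjes} by dominated convergence. The result is $D_0(\lambda)=(m+\mu(\lambda))I$, which is invertible unless $m$ is exceptional.
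\end{proof}

\begin{lemma}\label{inverse}
Let $V$ be a compact set of regular velocities. There are $\eta,C>0$ such that, for all $w\in V$,
\[
\big(M(w)\delta_0-K_w\big)^{-1}=M(w)^{-1}\delta_0+N_w,\qquad|N_w(t)|\le Ce^{-\eta t}.
\]
\end{lemma}

\begin{proof}
The map $(w,\eta)\mapsto M(w)\delta_0-e^{\eta t}K_w$ is continuous into $\mathcal W$. By Theorem~\ref{wiener} and Lemma~\ref{symbol}, its values on $V\times\{0\}$ are invertible. Invertibility is an open condition and $V$ is compact. So for some $\eta>0$ the inverses exist and are uniformly bounded on $V\times\{\eta\}$.

Multiplication by $e^{-\eta t}$ respects convolution, so $\|e^{\eta t}N_w\|_{L^1}\le C$. The identity $M(w)N_w=K_wM(w)^{-1}+K_w*N_w$ then gives the pointwise bound.
\end{proof}

\section{The time-dependent case}\label{timedep}
\begin{proof}[Proof of Theorem \ref{lin}]
Extend $b$ and $h$ by zero to times before $t_0$. Fix $t\in[t_0,t_1]$ and freeze the velocity at $w=v(t)$. Then $|v(\tau)-w|\le\delta(t-\tau)$ for $\tau\le t$. On $[t_0,t]$ we write the equation as
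\[
M(w)b-K_w*b=h+d ,
\]
where, by \eqref{comp},
\[
|d(t')|\le C\delta(t-t')|b(t')|+C\delta\int_{t'-T_0}^{t'}(t-\tau)|b(\tau)|\,d\tau .
\]
Apply the inverse from Lemma~\ref{inverse} and evaluate at time $t$. The factor $t-\tau$ is absorbed by half of the exponential decay, so
\[
|b(t)|\le C|h(t)|+Cy(t),\qquad y(t)=\int_{t_0}^te^{-\eta(t-\tau)/2}\big(|h(\tau)|+\delta|b(\tau)|\big)\,d\tau .
\]
This holds for every $t$, with the same constant. Hence
\[
y'\le(C\delta-\eta/2)\,y+(1+C\delta)|h| .
\]
For $C\delta\le\eta/4$, Gronwall's inequality gives the conclusion with $c=\eta/4$.
\end{proof}

\appendix
\chapter{The translation representation}
We recall the representation of Lax and Phillips \cite{LP} in the form used above. For real $u\in L^2(\R^3)$, let $\mathcal Ru(s,\om)$ be the function whose Fourier transform in $s$ is $i\kappa\,\widehat u(\kappa\om)$. This is the $s$-derivative of the Radon transform. We call a function even or odd according to its parity under $(s,\om)\mapsto(-s,-\om)$.

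By Plancherel's theorem and our normalization of $d\om$, $\mathcal R$ is unitary onto the odd real functions in $L^2(ds\,d\om)$. Moreover, $\mathcal R\partial_j=\om_j\partial_s\mathcal R$ and $\mathcal R[\rho(\cdot-q)]=\sigma'(s-\om\cdot q)$. The \emph{translation representation} of a pair $(E,B)$ is
\[
f=\Pi_\om\mathcal RE-\om\times\mathcal RB .
\]

\begin{lemma}\label{LP}
\begin{enumerate}
\item The map $(E,B)\mapsto f$ is unitary from the divergence-free pairs onto $\mathcal H$, and it turns $U(t)$ into $f\mapsto f(\cdot-t)$.
\item Under the constraints $\nabla\cdot E=\rho(x-q)$ and $\nabla\cdot B=0$, the field equations in \eqref{ML} are equivalent to the first equation in \eqref{tr}.
\item Under these constraints, with $\sigma$ and $\sigma'$ evaluated at $s-\om\cdot q$,
\[
\int(E+v\times B)\rho(x-q)\,dx=\iint\sigma'Lf,\qquad\int E\times B\,dx=\frac12\iint\om|f|^2-\iint\sigma f .
\]
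The first formula also holds for divergence-free pairs.
\item The soliton $W_v(\cdot-q)$ is represented by $-\sigma(s-\om\cdot q)\,g(v,\om)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathsf e=\mathcal RE$ and $\mathsf b=\mathcal RB$. The odd and even parts of $f$ are $\Pi_\om\mathsf e$ and $-\om\times\mathsf b$. Divergence-free pairs are those with $\om\cdot\mathsf e=\om\cdot\mathsf b=0$. This gives the unitarity.

The constraints in \eqref{ML} say that $\om\cdot\mathsf e=\sigma(s-\om\cdot q)$ and $\om\cdot\mathsf b=0$. The field equations say that
\[
\partial_t\mathsf e=\om\times\partial_s\mathsf b-\sigma'v,\qquad\partial_t\mathsf b=-\om\times\partial_s\mathsf e .
\]
Their components along $\om$ follow from the constraints. Their transverse components are equivalent to the odd and even parts of the transport equation in \eqref{tr}. This proves 2 and, with no source, the rest of 1.

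The function $\sigma'(s-\om\cdot q)$ is odd, and $\int\sigma\sigma'\,ds=0$. Hence
\[
\iint\sigma'\mathsf e=\iint\sigma'f,\qquad\iint\sigma'\mathsf b=\iint\sigma'\,\om\times f .
\]
Since $f+v\times(\om\times f)=Lf$, the formula for the force follows. For the momentum, write
\[
\mathsf e\times\mathsf b=-\big(\Pi_\om\mathsf e\cdot(\om\times\mathsf b)\big)\om+\sigma\,\om\times\mathsf b .
\]
The two terms are the even parts of $\frac12\om|f|^2$ and of $-\sigma f$. Integrating gives 3.

Finally, \eqref{sol} gives, at $k=\kappa\om$,
\[
i\kappa\big(\Pi_\om\widehat E_v-\om\times\widehat B_v\big)=-\kappa^2(1+\om\cdot v)\,\widehat\phi_v\,\Pi_\om v=-\hr(\kappa)\,g(v,\om).
\]
This is 4.
\end{proof}

\chapter{A self-sustained circular orbit}\label{circle}
The following example is in the spirit of Schott \cite{Sch} and Bohm--Weinstein \cite{BW}. It shows that Assumption~\ref{A} cannot be omitted from Theorem~\ref{main} when $v_+=0$.

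\begin{proposition}
There are a radial density $0\le\rho\in C_c^\infty$, a mass $m>0$, and a finite energy solution of \eqref{ML} with $q(t)=r(\cos\Omega t,\sin\Omega t,0)$, where $r,\Omega>0$.
\end{proposition}

\begin{proof}
Fix a nonzero radial $\rho_1\ge0$ in $C_c^\infty$. Let $\rho$ be its convolution with the uniform probability measure on the sphere of radius $\pi/\Omega$. Then
\[
\hr(\kappa)=\hr_1(\kappa)\,\frac{\sin(\pi\kappa/\Omega)}{\pi\kappa/\Omega}
\]
vanishes at every nonzero multiple of $\Omega$. By \eqref{mu} and dominated convergence,
\[
\Omega^2\mu(\Omega)\to-\frac1{3\pi^2}\int_0^\infty\kappa^2\hr_1(\kappa)^2\,d\kappa\qquad\text{as }\Omega\to\infty .
\]
Fix $\Omega$ so large that $\mu(\Omega)<0$.

For $r\Omega<1$ take the circular path $q$ and set $f=S_{v,q}+z$, where
\[
z(t,s+t,\om)=\int_{-\infty}^t\sigma\big(s+\vt_\om(\tau)\big)\,Dg\,a\,d\tau .
\]
This solves the transport equation in \eqref{tr}. The integral vanishes if $s+\vt_\om(t)<-R$. If $s+\vt_\om(t)>R$, it equals $\int_\R\sigma(s+\theta)G_\om'(\theta)\,d\theta$. This also vanishes, because $G_\om'$ has period $2\pi/\Omega$ and mean zero. So $f(t)\in\mathcal H$, and by Lemma~\ref{LP} it defines a finite energy solution of the field equations.

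The force on the particle is $\int_{-\infty}^tK(t,\tau)a(\tau)\,d\tau$. By symmetry, it lies in the plane of the motion and rotates with the particle, and $\|f(t)\|$ is constant. The first identity in the proof of Lemma~\ref{cons} then shows that the force is orthogonal to $v$. It therefore equals $m_r\,a(t)$ for a real number $m_r$ that does not depend on $m$.

By \eqref{comp}, $K(t,\tau)=K_0(t-\tau)+O(r)$. Lemma~\ref{symbol} then gives $m_r\to-\mu(\Omega)>0$ as $r\to0$. On a circular orbit $\dot p=m\Gamma a$. So for small $r$, the equation of motion holds with $m=m_r\sqrt{1-r^2\Omega^2}>0$.
\end{proof}

\end{document}
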